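\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Fick's law without detailed balance]{Fick's Law for Exclusion Processes with Slow Bonds\\ and no Detailed Balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{efx}, the heat equation was derived for a ring of boxes, each carrying a symmetric exclusion process, joined by bonds whose rate vanishes in the limit. In this work each box carries an exclusion process with arbitrary irreducible jump rates, subject only to a left-right symmetry, and the rate $\eps$ of the slow bonds is small but fixed. Such a system is in general neither reversible nor gradient, and its invariant measures are unknown. For profiles bounded away from the empty and the full density, we prove that the hydrodynamic limit is a nonlinear heat equation and that the current obeys Fick's law. The diffusion coefficient is the diffusivity of a second class particle, for which we prove a central limit theorem. Finally, the weak coupling limit and the hydrodynamic limit commute, and may be taken together at any relative speed. The proof is an induction on scales which makes no use of the invariant measures of the process.
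\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

How a macroscopic transport law arises from many small systems in weak contact is a basic question of non-equilibrium statistical mechanics. Exclusion processes with slow bonds are a natural place to study it. Franco, Gon\c calves and Neumann \cite{fgn} showed that a sufficiently slow bond blocks the symmetric exclusion process in the diffusive scale. Erhard, Franco and Xu \cite{efx} then considered $k$ boxes of $n$ sites separated by bonds of rate $n^{-\beta}$, $\beta>1$, in a longer time scale. They proved that the boxes behave as single sites, and that the heat equation appears as $n\to\infty$, however fast $k$ grows.

This is an instance of the two-step approach to transport laws, see \cite{gg,dl,lo} and the survey \cite{olla}. One first lets the coupling between cells vanish, which gives an autonomous dynamics for the conserved quantity, and then takes the hydrodynamic limit of that dynamics. The physical problem has the limits in the opposite order: the coupling is fixed and the number of cells goes to infinity. Much less is known about it. The Green--Kubo formula is expanded formally in the coupling in \cite{bhllo}, and Bricmont and Kupiainen \cite{bk} prove the diffusion of a small localized amount of energy in weakly coupled maps.

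The proofs in \cite{efx} rest on the reversibility of Bernoulli measures. The entropy and relative entropy methods \cite{kl,jm} need an explicit family of measures which is invariant, or becomes so in the limit. So do the non-gradient method \cite{va,qu}, its extension to mean zero exclusion \cite{ko} and its quantitative version \cite{fgw}. Once detailed balance is broken inside the boxes, no such family is available in general. In the Euler scale this obstacle was removed for attractive systems by Sepp\"al\"ainen \cite{se} and by Bahadoran, Guiol, Ravishankar and Saada \cite{bgrs}. For a system with a left-right symmetry the Euler flux vanishes, and these methods do not describe the transport.

In this paper we prove the diffusive limit at fixed coupling, for every irreducible exclusion dynamics in the boxes which has a left-right symmetry. The rates inside a box need not be close to symmetric ones, and the limit equation is nonlinear. We know of no earlier published diffusive hydrodynamic limit for a non-gradient lattice gas whose bulk invariant measures are unknown. There are two restrictions. The box is fixed, whereas it grows in \cite{efx}, and the admissible $\eps$ depends on the box and on the distance of the profile from the two extreme densities.

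Let us describe the method. On any fixed scale, the process is close to its weak coupling limit when $\eps$ is small. We show that closeness to a stochastic heat equation passes from one scale to the next. Attractiveness implies that the noise is almost additive. An additive noise can be tilted to imitate a smooth change of the initial state, and this gives a coupling which merges two copies of the process exactly. With that coupling we expand the mean error of the previous scale in the local slope and curvature of the height function. The terms which do not involve the curvature vanish by symmetry, the term linear in the curvature corrects the diffusion coefficient, and the rest contracts.

Several ingredients have known ancestors. The induction is in the spirit of \cite{bk,sz}. Lemma~\ref{comp} is a quantitative form of the macroscopic stability of Bramson and Mountford \cite{bm}, and Lemma~\ref{persist} preserves a modulus of continuity as in \cite{knv}. The area coupling of Section~\ref{s4} follows \cite{clmst,la}, and the last step is a monotone scheme argument as in \cite{bs}.

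The paper is organized in the following way. Section~\ref{s2} contains the results. In Section~\ref{s3} we introduce the couplings and state the main estimate. It is proved on a fixed scale in Section~\ref{s4} and on all scales in Section~\ref{s5}. The theorems are deduced in Section~\ref{s6}.

\section{Statement of results}\label{s2}

A \emph{box} is a set $V$ of $n$ sites, with jump rates $\xi(v,w)\geq0$ and two distinguished sites $\mf l,\mf r$. Throughout the article we assume that
\begin{itemize}
\item the directed graph $\{(v,w):\xi(v,w)>0\}$ is strongly connected;
\item there is an involution $\iota$ of $V$ with $\iota\mf l=\mf r$ and $\xi(\iota v,\iota w)=\xi(v,w)$ for all $v,w$.
\end{itemize}
Let $\bb T=\bb R/\bb Z$ and $\bb T_k=\bb Z/k\bb Z$. The \emph{exclusion process with slow bonds} is the Markov process on $\{0,1\}^{\bb T_k\times V}$ with generator
\begin{equation}\label{gen}
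(\mc L f)(\eta)\;=\;\sum_{x,y}\xi^\eps(x,y)\,\eta(x)\big(1-\eta(y)\big)\big[f(\eta^{x,y})-f(\eta)\big]\,.
\end{equation}
Here $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged, and the only nonzero rates are
\[
\xi^\eps\big((i,v),(i,w)\big)=\xi(v,w)\,,\qquad
\xi^\eps\big((i-1,\mf r),(i,\mf l)\big)=\xi^\eps\big((i,\mf l),(i-1,\mf r)\big)=\eps\,.
\]
The same formula defines the process on $\bb Z\times V$. The slow bond between boxes $i-1$ and $i$ is called bond $i$. Let $m_i$ be the number of particles in box $i$, let $J_t(i)$ be the net number of particles which cross bond $i$ to the right up to time $t$, and define the empirical measure
\[
\pi^k_t\;=\;\frac1k\sum_{i\in\bb T_k}m_i(t)\,\delta_{i/k}\,.
\]
We say that the initial laws are \emph{associated} to a measurable profile $\gamma:\bb T\to[0,n]$ if $\pi^k_0$ converges weakly to $\gamma(x)dx$ in probability. Nothing else is assumed about them.

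\begin{theorem}[Fixed coupling]\label{fixed}
For every compact interval $I\subset(0,n)$ there is $\eps_0>0$ with the following property. For each $\eps\in(0,\eps_0]$ there is a function $\Phi_\eps$ on $I$, whose derivative $D_\eps$ is positive and H\"older continuous, such that if the process is speeded up by $\eps^{-1}k^2$ and the initial laws are associated to $\gamma:\bb T\to I$, then for all $T>0$ and $G\in C(\bb T)$
\begin{equation}\label{hl}
\sup_{t\leq T}\Big|\langle\pi^k_t,G\rangle-\int_{\bb T}G(x)\rho_t(x)\,dx\Big|\;\longrightarrow\;0
\end{equation}
in probability as $k\to\infty$. Here $\rho$ is the weak solution of
\begin{equation}\label{pde}
\partial_t\rho=\partial_x^2\Phi_\eps(\rho)\,,\qquad\rho_0=\gamma\,.
\end{equation}
Moreover, Fick's law holds: in probability,
\begin{equation}\label{fick}
\sup_{t\leq T}\max_{i\in\bb T_k}\Big|\frac{J_t(i)}k+\Big(\partial_x\int_0^t\Phi_\eps(\rho_s)\,ds\Big)\Big(\frac ik\Big)\Big|\;\longrightarrow\;0\,.
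\end{equation}
\end{theorem}

The coefficient has the following microscopic description.

\begin{theorem}[Second class particle]\label{second}
Let $\rho\in I$ and $\eps\leq\eps_0$, and consider the process on $\bb Z\times V$ speeded up by $\eps^{-1}$. Let the boxes be initially independent, with $\rho$ particles on average, and replace the content of one site of box $0$ by a second class particle. Let $Q_t$ be the box which contains it at time $t$. Then, for almost every initial configuration, $Q_t/\sqrt t$ converges in law to a centered Gaussian of variance $2D_\eps(\rho)$, and $\bb E[Q_t^2]/t\to2D_\eps(\rho)$.
\end{theorem}

We now describe the weak coupling limit. An isolated box with $m$ particles has a unique invariant law. Let $g(m)$ be the probability under this law that $\mf r$, or equivalently $\mf l$, is occupied. By Lemma~\ref{sort}, $0=g(0)<\dots<g(n)=1$. For $\rho\in(0,n)$ choose $z>0$ so that the probability
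\[
\nu_\rho(m)\;\propto\;z^m\prod_{j=1}^m\frac{1-g(j-1)}{g(j)}\,,\qquad0\leq m\leq n\,,
\]
has mean $\rho$. Put $\Phi_0(\rho)=z/(1+z)$, extended by continuity to $[0,n]$, and $D_0=\Phi_0'$.

\begin{theorem}[The two limits commute]\label{joint}
As $\eps\to0$, $D_\eps\to D_0$ uniformly on compact subsets of $(0,n)$. If $\eps=\eps_k\to0$, arbitrarily slowly or fast, the process is speeded up by $\eps_k^{-1}k^2$, and the initial laws are associated to any $\gamma:\bb T\to[0,n]$, then \eqref{hl} holds with $\Phi_0$ in place of $\Phi_\eps$.
\end{theorem}

For symmetric rates, $g(m)=m/n$ and $\Phi_0$ is linear, as in \cite{efx}. For a different example take $V=\{\mf l,\mf r,c,d\}$, with rate one on each of the five arrows of the cycles $\mf l\to c\to d\to\mf l$ and $\mf r\to c\to d\to\mf r$. No jump inside a box can be reversed. Here $g=(0,\frac15,\frac12,\frac45,1)$, so that $D_0(0+)=\frac15$ and $D_0(2)=\frac5{18}$.

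\section{Couplings and the main estimate}\label{s3}

From now on the process is speeded up by $\eps^{-1}$, so that slow bonds have rate one. Unless otherwise stated it lives on $\bb Z\times V$. Constants $c,C$ may depend on the box and on $I$, but never on $\eps$, on $\rho\in I$ or on the scales.

\subsection{The graphical construction}
Each arrow carries a Poisson clock. When it rings, a particle at its tail jumps to its head if the head is empty. Unless we say otherwise, different copies of the process use the same clocks. Then discrepancies move and annihilate in pairs of opposite sign, and are never created. A single discrepancy is a second class particle.

A \emph{state} is a pair $\zeta=(\eta,h)$, where the height $h:\bb Z\to\bb Z$ satisfies $h(i+1)-h(i)=m_i$ and evolves by $h_t=h_0-J_t$. \emph{Position} $i$ comprises box $i$, the height $h(i)$, and the clocks of box $i$ and bond $i$. The dynamics commutes in law with translations, with the addition of integers to $h$, and with the \emph{reflection} which sends $(i,v)$ to $(-1-i,\iota v)$ and $h$ to $-h(-\,\cdot\,)$.

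Boxes communicate only through slow bonds. Hence $|h_t(i)-h_0(i)|$ is bounded by a Poisson variable of mean $2t$, and for $d\geq Ct$ the probability that a given position influences, or is influenced by, positions at distance at least $d$ before time $t$ is at most $Ce^{-d}$. We refer to these two facts as \emph{finite speed}.

\begin{lemma}\label{sort}
There is a finite sequence of arrows of $V$ after which any two configurations of a box are ordered. An isolated box with $m$ particles has a unique invariant law, and $g$ is strictly increasing.
\end{lemma}
\begin{proof}
Given two unordered configurations, take a shortest directed path joining two discrepancies of opposite signs. It contains no other discrepancy. Ringing its arrows repeatedly pushes the particles to its end, after which the two configurations agree on it. Iterating orders the pair. As order is preserved, we can treat all pairs in turn. After this sequence the configuration depends only on the number of particles, which gives uniqueness.

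A nested family of configurations with $0,1,\dots,n$ particles evolves as the exclusion process with $n$ classes. On a directed cycle this process is irreducible, see \cite{fm}. Every arrow lies on a cycle, so the classes at its ends can be exchanged, and the process is irreducible on all $n!$ orderings. Thus $g(m)-g(m-1)$, the stationary probability that class $m$ is at $\mf r$, is positive.
\end{proof}

\subsection{The comparison lemma}
Discrepancies can pass each other inside a box, so the order of heights is not preserved. It is preserved up to a logarithm.

\begin{lemma}\label{comp}
Let $\eps$ be small, depending only on the box. Consider two states, on $\bb Z$ or on a ring, whose configurations differ in at most $w$ boxes (with the same number of particles, in the case of a ring). Then $d=h-h'$ satisfies
\[
\bb P\Big[\sup_{t,i}d_t(i)\geq\sup_id_0(i)+s\Big]\;\leq\;Cwe^{-s}\,,\qquad s\geq1\,.
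\]
\end{lemma}
\begin{proof}
Let $U_i\leq C$ be the expected time needed to order the two configurations of box $i$ in an isolated box with rates $\xi$. We claim that, for a small constant $\vartheta$,
\[
\Gamma\;=\;\sum_i\big|e^{d(i+1)}-e^{d(i)}\big|+\vartheta\sum_ie^{d(i)}U_i
\]
is a supermartingale. The clocks of an unordered box $i$ give it the drift $-\vartheta\eps^{-1}e^{d(i)}$. Since $|d(i+1)-d(i)|\leq n$, a ring at bond $i$ changes $\Gamma$ by at most $Ce^{d(i)}$. For small $\eps$ this is compensated whenever box $i-1$ or box $i$ is unordered.

Suppose that both are ordered. If the ring annihilates two discrepancies, the boxes stay ordered and the first sum decreases. If it moves a discrepancy into a box with no opposite one, the boxes stay ordered and $d(i-1),d(i),d(i+1)$ is monotone before and after, so $\Gamma$ is unchanged. If it moves a discrepancy into a box with an opposite one, then $d(i)$ was a strict local extremum and moves towards its neighbours. The first sum loses at least $e^{d(i)}$, and the second term gains at most $C\vartheta e^{d(i)}$. This proves the claim.

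Initially $\Gamma\leq Cw\exp(\sup d_0)$. The maximum of $d$ first reaches a new level $j$ at a single bond, and then $\Gamma\geq e^j/2$. The maximal inequality concludes the proof.
\end{proof}

By finite speed, if $h\leq h'+B$ on $[x-w,x+w]$ and $w\geq Ct$, then
\begin{equation}\label{loccomp}
\bb P\big[h_t(x)>h'_t(x)+B+s\big]\;\leq\;Cwe^{-s}+Ce^{-w}.
\end{equation}

\subsection{Main estimate}
Fix $\rho\in I$ and write $u(x)=h(x)-\rho x$. We use the exponents
\[
\kappa=10^{-2},\quad a=10^{-7},\quad\alpha=\tfrac12+b,\quad\delta=\frac{ab}{100},\quad\theta=\frac{\delta b^2}{20000},\quad q=\frac{b^2p}{1000}\,.
\]
Here $b>0$ is a sufficiently small absolute constant, and $p$ is a sufficiently large one, chosen after $b$. By $O(b)$ we mean an exponent bounded by an absolute multiple of $b$. The symbols $\nabla,\Delta$ denote the discrete gradient and Laplacian.

A state is \emph{$(\Lambda,B)$-regular} on an interval if $|u(x)-u(y)|\leq\Lambda|x-y|^\alpha+B$ there. It is \emph{$L$-regular} if it is $(\Lambda_L,L^b)$-regular on $[-L^3,L^3]$, where $\Lambda_L=1+1/\log L$. It is \emph{flat} if $u$ has oscillation at most one. An \emph{elementary move} takes a particle to an empty site of the same box or of an adjacent box.

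\begin{definition}
Property $\mc H(L)$ holds if there is $D_{(L)}\in[\frac12D_0(\rho),2D_0(\rho)]$ such that, for every $L$-regular initial state $\zeta$ and all $t\leq L^2$:
\begin{enumerate}
\item[(H1)] $|\bb Eu_t(0)-e^{tD_{(L)}\Delta}u(0)|\leq L^{1/2-\kappa}$;
\item[(H2)] $\|u_t(0)-e^{tD_{(L)}\Delta}u(0)\|_p\leq L^{1/2+b/2}$;
\item[(H3)] a second class particle added to box $0$ satisfies $\|\sup_{s\leq L^2}|Q_s|\|_q\leq L^{1+\delta}$;
\item[(H4)] an elementary move of $\zeta$ involving box $0$ changes the law of $\zeta_{L^2}$ by at most $L^{-3/2+a}$ in total variation;
\item[(H5)] if $\zeta$ is flat and $J$ is an interval of $\lceil L^{1+3b}\rceil$ points, then $\Var\sum_{x\in J}u_{L^2}(x)\geq L^{2-b}|J|$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
There are $L_0$ and $\eps_0>0$ such that $\mc H(L)$ holds for all $L\geq L_0$, $\rho\in I$ and $\eps\leq\eps_0$.
\end{theorem}

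A \emph{$\Lambda$-profile} is a function $v:\bb Z\to\bb R$ with $\nabla v\in[-\rho,n-\rho]$ and $|v(x)-v(y)|\leq\Lambda|x-y|^\alpha$. The heat semigroup preserves $\Lambda$-profiles. We write $[v]$ for any state with $h(x)=\lfloor v(x)+\rho x\rfloor$. If a state is $(\Lambda,B)$-regular on an interval, there is a $\Lambda$-profile with
\begin{equation}\label{profile}
v\;\leq\;u\;\leq\;v+B
\end{equation}
on that interval: extend $u$ from the interval by constants, and put $v(x)=\inf_y\{u(x+y)+\Lambda|y|^\alpha\}$.

Testing (H1) on $[v]$, with $v(x)=\frac12\sqrt L\cos(x/L)$ and $t=L^2$, shows that two coefficients satisfying (H1) on scales in $[L,2L]$ differ by at most $CL^{-\kappa}$. Therefore, if $\mc H$ holds on all scales in $[L,L']$,
\begin{equation}\label{cauchy}
|D_{(L)}-D_{(L')}|\;\leq\;CL^{-\kappa}.
\end{equation}

The next lemma says that regularity persists, and that the additive constant improves with time.

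\begin{lemma}\label{persist}
Let $L$ be large and assume {\rm(H2)} on all scales in $[L^{b/20},L/2]$. Let $\zeta$ be $(\Lambda,B)$-regular on $[-W,W]$, where $W\leq L^3$, $1\leq\Lambda\leq\Lambda_{L/2}-L^{-\theta}$ and $B\leq2L^b$. Put
\[
B(t)=\max\{B-tL^{-5b},L^{b/10}\}\,,\qquad W(t)=W-t\log^2L\,.
\]
With probability at least $1-L^{-4q}$, for all $t\leq L^2$ the state $\zeta_t$ is $(\Lambda+L^{-\theta},2B(t))$-regular on $[-W(t),W(t)]$.
\end{lemma}
\begin{proof}
By finite speed it suffices to prove this at integer times, with $B(t)$ in place of $2B(t)$. Suppose that it holds at time $t-s$, and let $v$ be the profile given by \eqref{profile}. Let $\ell\in[L^{b/20},L/2]$ and $1\leq s\leq\ell^2$ be integers. Apply (H2) to $[v]$, and then \eqref{loccomp}. For $|x|\leq W(t)$ we get
\begin{equation}\label{onestep}
-2\ell^{1/2+2b/3}\;\leq\;u_t(x)-e^{sD_{(\ell)}\Delta}v(x)\;\leq\;B(t-s)+2\ell^{1/2+2b/3},
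\end{equation}
except with conditional probability $2L^{-b^2p/120}$. We discard these exceptional events for all $t,s,\ell,x$, and argue by induction on $t$.

Let $r=|x-y|$. If $r\leq B(t)/n$, then $|u_t(x)-u_t(y)|\leq B(t)$. Otherwise let $\ell=Kr$, with $K$ a large integer constant, and suppose first that $\ell\leq L/2$. Take $s=\min\{t,\ell^2\}$. The increment of $e^{sD_{(\ell)}\Delta}v$ between $x$ and $y$ is at most $\Lambda r^\alpha$. Indeed, if $s=t$ then $v$ can be taken to be a $\Lambda$-profile, and if $s=\ell^2$ the increment is at most $CK^{\alpha-1}r^\alpha$ by \eqref{heat2}. Moreover $B(t-s)-B(t)\leq\min\{\ell^2L^{-5b},2L^b\}\leq C\sqrt r$. Thus
\[
|u_t(x)-u_t(y)|\;\leq\;\Lambda r^\alpha+B(t)+Cr^{1/2+2b/3}.
\]
If $\ell>L/2$, the same bound follows from at most five consecutive applications of \eqref{onestep} on scale $\lfloor L/2\rfloor$, starting at time zero. Since $r\geq L^{b/10}/n$, the last term is at most $L^{-\theta}r^\alpha$.
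\end{proof}

\section{Fixed scale}\label{s4}

In this section we prove the following result, which starts the induction.

\begin{proposition}\label{base}
If $L_0$ is large, then for every $L_1$ there is $\eps_0>0$ such that $\mc H(L)$ holds with $D_{(L)}=D_0(\rho)$ for all $L\in[L_0,L_1]$, $\rho\in I$ and $\eps\leq\eps_0$.
\end{proposition}

\subsection{The averaged process}
The averaged process records only the heights. Each ring of a slow arrow carries independent marks $U,U'$ with distribution function $g$. If its tail and head boxes hold $m$ and $m'$ particles, a jump occurs when $U\leq m$ and $U'>m'$. This is the misanthrope process \cite{ct} with rates $g(m)(1-g(m'))$. One checks directly that common marks preserve the order of heights, that the product measure $\nu$ with marginals $\nu_\rho$ is reversible, that $E_{\nu_\rho}[g]=\Phi_0(\rho)$, and that
\begin{equation}\label{grad}
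\text{the drift of }h(i)\text{ is }g(m_i)-g(m_{i-1})\,.
\end{equation}
A second class particle which shares its box with $m$ other particles jumps to each side at the same rate $g(m+1)-g(m)\in[c,1]$.

Two second class particles, each added separately to the same configuration, cannot cross without meeting, and they stay together once they meet. On an isolated segment of $d$ boxes they therefore meet before time $Cd^2$ with probability at least $1/2$. By path coupling, the spectral gap on the segment is at least $c/d^2$ for every number of particles.

\begin{lemma}\label{avg}
For large $L$, the averaged process satisfies $\mc H(L)$ with $D_{(L)}=D_0(\rho)$ and with a factor two to spare in each inequality.
\end{lemma}
\begin{proof}
(H3) holds because $Q$ is a martingale with bounded jump rates.

\emph{Proof of {\rm(H1)} and {\rm(H2)}.} Let $S_t=e^{tD_0(\rho)\Delta}$ and $f(m)=g(m)-\Phi_0(\rho)-D_0(\rho)(m-\rho)$. By \eqref{grad}, $u_t(0)-S_tu(0)$ is the sum of a martingale, whose $L^p$ norm is at most $C\sqrt L$, and of
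\[
\mc E\;=\;\int_0^t\sum_iG_s(i)f(m_i(s))\,ds\,,\qquad G_s(i)=S_{t-s}(0,i)-S_{t-s}(0,i+1)\,.
\]
We first estimate $\mc E$ in equilibrium. Divide $\bb Z$ into blocks $A$ of length $d=\lfloor L^{1/5}\rfloor$. Replacing $G_s$ by its block averages $G_{s,A}$ costs $Cd\log L$, and $\sum_AG_{s,A}^2\leq Cd^{-1}(1+t-s)^{-3/2}$. Write $\sum_{i\in A}f(m_i)=Y_A+Y_A'$, where $Y_A$ is the conditional expectation given the number $N_A$ of particles in $A$.

By Lemma~\ref{KL}, $|Y_A|\leq C+C(N_A-\rho d)^2/d$. So the $Y_A$ are independent and centered, with bounded subexponential norms. By Bernstein's inequality and stationarity, their contribution to $\mc E$ has subexponential norm at most $C\int_0^t(\sum_AG_{s,A}^2)^{1/2}ds\leq CL^{0.4}$.

By the spectral gap, $|\int Y'_AF^2d\nu|\leq Cd^2\,\mf D_A(F)^{1/2}$ whenever $\int F^2d\nu=1$, where $\mf D_A$ is the Dirichlet form of the block. By Lemma~\ref{KL}, the logarithmic Laplace transform at $\lambda$ of the contribution of the $Y_A'$ is at most $C\lambda^2d^4\int_0^t\sum_AG_{s,A}^2ds\leq C\lambda^2d^3$. Altogether,
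\begin{equation}\label{bg}
\bb P_\nu\big[|\mc E|>L^{0.48}\big]\;\leq\;C\exp(-cL^{0.08})\,.
\end{equation}

Now let $\zeta$ be $L$-regular, and let $\zeta'$ have law $\nu$, with $h'(0)=h(0)$. The event that $|u'-u|\leq L^{0.48}$ on $[-L^{1+b},L^{1+b}]$ has probability at least $\exp(-L^{0.05})$. To see this, choose $r$ with $r^\alpha\sim L^{0.48}/100$ and require $h'=h$ at the multiples of $r$. By the local limit theorem for tilted sums, each of these $L^{0.04+O(b)}$ constraints costs a factor at least $\exp(-L^{O(b)})$. Given them, each piece stays within $r^\alpha$ of its chord with probability at least $1/2$, by Hoeffding's inequality for sampling without replacement.

Condition $\zeta'$ on this event. By \eqref{bg}, the $L^p$ norm of its $\mc E$ is at most $2L^{0.48}$. Adding or removing particles outside $[-L^{1+b},L^{1+b}]$ affects the origin before time $L^2$ with superpolynomially small probability, by the description of second class particles. So the order of heights gives $\|u_t(0)-u'_t(0)\|_p\leq2L^{0.48}$, and (H1) and (H2) follow.

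Lemma~\ref{persist} now applies to the averaged process, with the same proof. Call a bond \emph{active} unless its two boxes are both empty or both full. Jumps across an active bond occur at rate at least $c$. In a $(2,B)$-regular state with $B\geq1$, every interval of length $CB$ contains an active bond.

\emph{Proof of {\rm(H5)}.} By \eqref{grad}, a unit change of one height changes the expected sum of all heights by exactly one at all later times. If it is made in the middle half of $J$, the part of this change which lies outside $J$ before time $L^2$ is $o(1)$. The quadratic variation of the Doob martingale of $\sum_Ju_{L^2}$ thus gives a variance at least $cL^2|J|L^{-b/10}$.

\emph{Proof of {\rm(H4)}.} Let $h\leq h'$ differ by one at a single bond. Use common clocks and marks at the bonds where the heights agree, and independent ones on the set $\Sigma$ where they differ. The order is preserved. By \eqref{grad}, the area $\mc A=\sum(h'-h)$ is a martingale, with jumps $\pm1$. Let $\sigma$ be the minimum of $L^2$ and the first time at which $\mc A=0$, or $\mc A\geq L^{3/2}$, or $\Sigma$ leaves $[-L^{5/2},L^{5/2}]$, or the conclusion of Lemma~\ref{persist} fails for one of the copies.

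Before $\sigma$ we have $\mc A\leq CL^b|\Sigma|^{1+\alpha}$. Each component of $\Sigma$ contains a bond which is active for $h'$, because otherwise $h'$ would have constant slope $0$ or $n$ across it, forcing $h=h'$. Hence $\Sigma$ contains at least $cL^{-b}|\Sigma|$ active bonds, and $\mc A$ jumps at rate at least $L^{-O(b)}\mc A^{2/3}$. So $\mc A^{4/3}$ has drift at least $L^{-O(b)}$, and
\[
\bb E\sigma\;\leq\;L^{O(b)}\,\bb E\mc A_\sigma^{4/3}\;\leq\;L^{1/2+O(b)}.
\]
Since $\bb P[\mc A_\sigma\geq L^{3/2}]\leq L^{-3/2}$, the copies differ at time $L^2$ with probability at most $L^{-3/2+O(b)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{base}}
Fix a bounded space-time region and condition on the rings of the slow clocks in it. As $\eps\to0$, with probability tending to one, every box of the region performs the sequence of Lemma~\ref{sort} before the first ring, between any two consecutive rings, and after the last one. On this event the configuration of a box just before a ring is the $m$-th member of a nested family, where $m$ is its number of particles, and the family depends only on the internal clocks since the previous ring. The smallest $m$ for which $\mf r$ (or $\mf l$) is occupied plays the role of the mark. These marks converge in law to independent variables with distribution function $g$.

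Thus, with probability tending to one and simultaneously for all initial states, the heights follow the averaged dynamics in the region. Finite speed gives localization and uniform integrability, so (H1), (H2), (H3) and (H5) follow from Lemma~\ref{avg}. For (H4), couple the slow clocks as in the proof of that lemma and use common internal clocks. If the heights have merged, so have the configurations at the final time. \qed

\section{Induction on scales and Proof of Theorem~\ref{main}}\label{s5}

Take $L_0$ large and apply Proposition~\ref{base} with $L_1=L_0^{20/b}$. It suffices to prove $\mc H(L)$ for $L>L_1$, assuming $\mc H(\ell)$ for all $\ell\in[L_0,L/2]$. Section~\ref{s51} contains the locality estimates. In Section~\ref{s52} we show that the noise is additive, and in Section~\ref{s53} we tilt it. The five estimates are proved in Sections~\ref{s54} and~\ref{s55}.

\subsection{Some auxiliary results}\label{s51}
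Put $D=D_{(L/2)}$ and
\begin{gather*}
S_t=e^{tD\Delta},\qquad Z_t=u_t-S_tu\,,\qquad r_t(\zeta)=\bb E_\zeta Z_t\,,\\
M=L^a,\qquad R_\ell=\ell^{1+3\delta},\qquad e_\ell=\ell^{1/2-\kappa+b}.
\end{gather*}
Fix a flat state $\zeta^0$ with $|u^0|\leq1$.

A state is \emph{good} if it is $(\Lambda_L+CL^{-\theta},CL^{b/10})$-regular on $\{|x|\leq L^3-CL^{5/2}\}$. The constant $C$ is allowed to increase a bounded number of times during the proof. With this convention, a translate of a good state by $O(L^{5/2})$ is good, and by Lemma~\ref{persist} a good state stays good up to time $L^2$ except with probability $L^{-4q}$. Translates of a good state by at most $L^3/2$ are $\ell$-regular for
\begin{equation}\label{range}
L^{1/9}\leq\ell\leq L/2\,.
\end{equation}
Hence, by \eqref{cauchy} and \eqref{heat2}, for good $\zeta$, such $\ell$, $t\leq\ell^2$ and $|x|\leq L^3/4$,
\begin{equation}\label{known}
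|r_t(\zeta)(x)|\leq Ce_\ell\,,\qquad\|Z_t(x)\|_p\leq2\ell^{1/2+b/2}.
\end{equation}

An event is \emph{likely} if it fails with probability at most $L^{-\theta p}$. Each exceptional event below is a union of at most $L^{100}$ events of probability $O(L^{-\delta q/9})$. For large $p$, even the square root of its probability is at most $L^{-\theta p}$. By finite speed, every fixed moment norm of $Z_t(x)$ is $O(L^2)$ for all states. So exceptional events contribute $O(L^{-100})$ to first and second moments. We call such errors \emph{negligible} and omit them, as we omit the tails of heat kernels.

\begin{lemma}\label{path}
Let $\zeta,\zeta'$ be good, with $|h(0)-h'(0)|\leq L^3$. After a modification of $\zeta'$ outside $[-L^3,L^3]$, which is not needed if the states coincide there, they can be joined through good states by $O(L^6)$ elementary moves. At most $C(1+|h(x)-h'(x)|)$ moves involve box $x$, and none does if the states coincide at positions $x$ and $x+1$.
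\end{lemma}
\begin{proof}
Both heights have slope $\rho$ on average in the window, but not necessarily outside it. If they do not coincide outside, we continue \emph{both} states there with slope $\rho$, and then bend $h'$ to meet $h$ within distance $CL^3$; by finite speed, such modifications have no effect in our applications. It suffices to go from $h$ to $h\wedge h'$, and likewise from $h'$. The heights $h\wedge(h'+j)$, $j\geq0$, are good, and consecutive ones differ by at most one. Given heights $h^1\geq h^2$ which differ on a finite set, $h^1$ can be lowered at a point of this set which maximizes $h^1(x)-nx/2$. Each lowering is an elementary move. At the end we rearrange the particles inside the boxes.
\end{proof}

\begin{lemma}\label{local}
Let $\ell$ satisfy \eqref{range}. Consider two states as in Lemma~\ref{path} which coincide outside a set $\Sigma$. Let their clocks coincide outside $\Sigma$, and be either equal or independent on $\Sigma$. It is likely that, up to time $\ell^2$, the processes coincide at all $|x|\leq L^3/4$ with $\operatorname{dist}(x,\Sigma)\geq R_\ell/2$. If $\Sigma\subset[-L^2,L^2]$, the restriction on $|x|$ can be dropped.
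\end{lemma}
\begin{proof}
By finite speed, we may ignore differences outside $[-L^3/2,L^3/2]$, and the last assertion follows from the first. Two states related by an elementary move are obtained from a third one by adding a second class particle. By (H3), they differ only within distance $\ell^{1+2\delta}+2$ of the move, except with probability $2\ell^{-\delta q}$. With Lemma~\ref{path}, this settles the case of equal clocks.

Now resample the clocks one position and one unit time interval at a time. Two consecutive processes differ, during that time interval, only within distance $\log^2L$ of that position. At its end both are good, and afterwards they use the same clocks. So the first case applies.
\end{proof}

Consequently, for good $\zeta$ and $t\leq\ell^2$, the value $r_t(\zeta)(x)$ depends negligibly on the state beyond distance $R_\ell$ from $x$. Freezing the distant clocks and truncating with \eqref{known}, we also obtain a \emph{local version} $\widehat Z_t(x)$, likely equal to $Z_t(x)$, such that
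\begin{equation}\label{hat}
|\widehat Z_t(x)|\leq\ell^{1/2+b/2+\delta}\quad\text{and}\quad\widehat Z_t(x)\text{ depends only on the clocks within }R_\ell\text{ of }x\,.
\end{equation}

\subsection{Additivity of the noise}\label{s52}

\begin{proposition}\label{add}
Let $L^{9/10}\leq\ell\leq L/2$ and $\tau=\ell^2$. Run a good state $\zeta$ and the state $\zeta^0$ with the same clocks. Then $\|Z^\zeta_\tau(0)-Z^{\zeta^0}_\tau(0)\|_2\leq\ell^{1/2-\kappa/10}$.
\end{proposition}
\begin{proof}
\emph{Step 1: few discrepancies.} By Lemma~\ref{local} we may assume that $u$ is constant, up to rounding, on each side of $[-R_\ell,R_\ell]$. Average the profile \eqref{profile} over $\lfloor\sqrt\ell\rfloor$ consecutive translates, and make the result constant on each side of that interval. This gives a profile $v$ with $|v-u|\leq\ell^{1/3}$ and $|\nabla v|\leq C\ell^{(\alpha-1)/2}$. Divide $[-R_\ell,R_\ell]$ into intervals of length about $\ell^{1/5}$. Adding to or removing from $\zeta^0$ at most one particle in each, and shifting the heights, we get a good state whose centered height is $v+O(1)$. By Lemma~\ref{comp}, replacing $\zeta$ by this state costs $C\ell^{1/3}$. So we may assume that $\zeta$ and $\zeta^0$ have at most $\ell^{4/5+O(b)}$ discrepancies, at time zero and hence at all times.

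\emph{Step 2: decomposition in time.} For a dyadic subinterval $J=[s,s+t]$ of $[0,\tau]$, with halves $J',J''$, define
\begin{align*}
W_J&=u_{s+t}-S_tu_s-r_t(\zeta_s)\,,\\
N_J&=W_J-S_{t/2}W_{J'}-W_{J''}=S_{t/2}r_{t/2}(\zeta_s)+r_{t/2}(\zeta_{s+t/2})-r_t(\zeta_s)\,.
\end{align*}
Stop the subdivision at a length $\ell_0^2$ with $\ell_0\asymp\ell^{1/8}$, and write $S^J=S_{\tau-s-t}$. Then
\begin{equation}\label{dyadic}
Z_\tau\;=\;r_\tau(\zeta)+\sum_{|J|>\ell_0^2}S^JN_J+\sum_{|J|=\ell_0^2}S^JW_J\,.
\end{equation}
Consider the intervals of a given length $\lambda^2$, and let $Y_J$ be $N_J$ or $W^\zeta_J-W^{\zeta^0}_J$. Given the past at the beginning of $J$, the field $Y_J$ is centered. By Lemma~\ref{local}, its covariances are negligible beyond distance $CR_\lambda$. Therefore
\begin{equation}\label{cov}
\bb E\Big[\Big(\sum_JS^JY_J(0)\Big)^2\Big]\;\leq\;\bb E\big[Y_{J_*}(0)^2\big]+CR_\lambda\sum_{J\neq J_*}\sum_xS^J(0,x)^2\,\bb E\big[Y_J(x)^2\big]\,,
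\end{equation}
where $J_*$ is the last interval.

By \eqref{heat1}, $\sum_{J\neq J_*}\sum_xS^J(0,x)^2\leq C\ell/\lambda^2$, and by \eqref{known}, $\|N_J(x)\|_2\leq Ce_\lambda$. So for $Y=N$ the right side of \eqref{cov} is at most $\ell^{1+O(b)}\lambda^{-2\kappa}$. Summing over the $O(\log\ell)$ lengths, the first two terms of \eqref{dyadic} have $L^2$ norm at most $\ell^{1/2-\kappa/8+O(b)}$, for both initial states.

Now take $\lambda=\ell_0$ and $Y_J=W^\zeta_J-W^{\zeta^0}_J$. The conditional second moment of $Y_J(x)$ is at most $C\ell_0^{1+b}$. It is negligible unless there is a discrepancy within $R_{\ell_0}$ of $x$ at the beginning of $J$, which happens for at most $\ell^{4/5+O(b)}\ell_0$ positions. Since $\sum_{J\neq J_*}\max_xS^J(0,x)^2\leq C\ell_0^{-2}\log\ell$, the right side of \eqref{cov} is at most $\ell^{4/5+1/8+O(b)}$. This finishes the proof.
\end{proof}

\subsection{The shifting lemma}\label{s53}
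Let $\ell_1=LM^{-1000}$. Fix $t,s,w$ with $L/M\leq s\leq\sqrt t\leq L$ and $s\leq w\leq LM$. For a function $\phi$ supported in $[-w,w]$, put
\[
A(\phi)=\max_{0\leq j\leq4}s^j\|\nabla^j\phi\|_\infty\,,\qquad\|\phi\|=\ell_1^{b/2}w^{1/2}s^{-1}A(\phi)\,.
\]
The following lemma is an approximate Cameron--Martin theorem.

\begin{lemma}\label{shift}
There are finitely many independent centered variables $X_\beta$, depending on the clocks in $[-2w,2w]\times[0,t]$, and linear forms $c_\beta$, such that $\sum_\beta c_\beta(\phi)^2\,\bb EX_\beta^2\leq C\|\phi\|^2$ and the following holds when $\|\phi\|\leq1$. The product $\Psi_\phi=\prod_\beta(1+c_\beta(\phi)X_\beta)$ is a probability density. There is a coupling of clocks $\omega\sim\bb P$ and $\omega'\sim\Psi_\phi\bb P$, equal outside $[-2w,2w]$, such that if good states $\zeta,\zeta'$ are run with $\omega,\omega'$ respectively, then
\begin{equation}\label{shifted}
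\bb E\big|u'_t(x)-u_t(x)-S_t(u'-u)(x)-\phi(x)\big|\;\leq\;L^{1/2}M^{-200},\qquad|x|\leq L^2.
\end{equation}
\end{lemma}

Expanding in the orthogonal products of the $X_\beta$ gives, for $\|\phi\|+\|\psi\|\leq1$,
\begin{equation}\label{taylor}
\|\Psi_\phi-1\|_2\leq C\|\phi\|\,,\qquad
\Big\|\Psi_{\phi+\psi}-\Psi_\phi-\sum_\beta c_\beta(\psi)X_\beta\Big\|_2\leq C\|\psi\|\big(\|\phi\|+\|\psi\|\big)\,.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{shift}]
\emph{Step 1: a linear representation.} Let $\tau_1=\ell_1^2$. Let $\widehat Z_j$ be the local version \eqref{hat} of $Z_{\tau_1}$, on scale $\ell_1$, for the state $\zeta^0$ run with the clocks of $[t-(j+1)\tau_1,t-j\tau_1]$. Put $\mc W=\sum_jS_{j\tau_1}\widehat Z_j$, the sum being over the intervals contained in $[0,t]$. Apply Proposition~\ref{add} in each of these, and \eqref{known} in the remaining initial interval. For every good state we obtain
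\begin{equation}\label{linear}
\|(u_t-S_tu-\mc W)(x)\|_2\;\leq\;CM^{2000}L^{1/2-\kappa/10}+C\ell_1^{1/2+b/2}\;\leq\;L^{1/2}M^{-400}.
\end{equation}

\emph{Step 2: the tilt.} Let $N=\lfloor s^2/\tau_1\rfloor\geq M^{1997}$ and $A=A(\phi)$. For $0\leq j<N$ let
\[
f_j\;=\;\frac\phi N-\Big(1-\frac{j+1}N\Big)\tau_1D\Delta\phi\,.
\]
Then $|f_j|\leq CA/N$ and $f_j=(1-\frac jN)\phi-(1-\frac{j+1}N)S_{\tau_1}\phi+O(A/N^2)$, so that
\begin{equation}\label{control}
\sum_{j<N}S_{j\tau_1}f_j\;=\;\phi+O(A/N)\,.
\end{equation}
Let $d=\lceil\ell_1^{1+3b}\rceil$ and divide $\bb Z$ into cells of length $3d$. An index $\beta$ is a pair formed by some $j<N$ and a cell meeting $[-w-1,w+1]$. Let $X_\beta$ be the sum of $\widehat Z_j$ over the middle third of the cell, minus its mean. These variables are independent, and each $\widehat Z_j(y)$ shares clocks with at most one of them, namely that of its own cell. By (H5) and \eqref{hat},
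\[
\bb EX_\beta^2\geq\tfrac12\ell_1^{2-b}d\,,\qquad
v_\beta:=\sum_y\Cov(\widehat Z_j(y),X_\beta)=\bb EX_\beta^2+O(\ell_1^{3+b+8\delta})\geq\tfrac12\bb EX_\beta^2\,.
\]
Let $c_\beta$ be the sum of $f_j$ over the cell, divided by $v_\beta$. There are at most $CNw/d$ indices, so
\[
\sum_\beta c_\beta^2\,\bb EX_\beta^2\;\leq\;C\,\frac{Nw}d\cdot\frac{d^2A^2}{N^2\ell_1^{2-b}d}\;\leq\;C\|\phi\|^2.
\]
If $\|\phi\|\leq1$, then $A\leq\sqrt s$ and $|c_\beta X_\beta|\leq\varpi:=L^{O(b)}N^{-3/4}<1$. Thus $\Psi_\phi$ is a density. We couple $\omega$ and $\omega'$ independently in the space-time cells, so that they differ in a given one with probability at most $\varpi$.

\emph{Step 3: effect on $\mc W$.} The field $Y_j=\widehat Z_j(\omega')-\widehat Z_j(\omega)$ has mean $c_\beta\Cov(\widehat Z_j(y),X_\beta)$ at a point $y$ of the cell of $\beta$. This mean is bounded by $L^{O(b)}A/N$, and has the same sum as $f_j$ on each cell. By \eqref{heat1},
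\[
|S_{j\tau_1}(\bb EY_j-f_j)|\;\leq\;L^{O(b)}AN^{-1}(1+j)^{-1/2}.
\]
With \eqref{control}, the mean of $\mc W(\omega')-\mc W(\omega)$ is $\phi+O(L^{1/2+O(b)}N^{-1/2})$. The fields $Y_j$ are independent, have range of dependence $Cd$, and satisfy $\bb EY_j(y)^2\leq\varpi\ell_1^{1+O(b)}$. So the variance of $\mc W(\omega')-\mc W(\omega)$ at any point is at most $L^{O(b)}\varpi\ell_1\sqrt N\leq L^{1+O(b)}N^{-3/4}$.

Finally, $\|\Psi_\phi\|_2\leq C$, so \eqref{linear} holds for $\omega'$ in $L^1$, up to a constant. These estimates give \eqref{shifted}.
\end{proof}

\subsection{Estimate of the mean}\label{s54}
From now on, except in Lemma~\ref{clt},
\[
\ell=L/M\,,\qquad\tau=\ell^2,\qquad R=R_\ell\,,\qquad e=e_\ell\,.
\]
Define $F(\zeta)=\bb E_\zeta[r_\tau(\zeta_\tau)(0)]$. This function changes sign under the reflection, is invariant under shifts of the height, and is $O(e)$ on good states. By (H4), an elementary move between good states changes it by at most $Ce\ell^{-3/2+a}$. By Lemma~\ref{local}, the change is negligible if the move is made outside $[-2R,2R]$. So for states as in Lemma~\ref{path},
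\begin{equation}\label{lip}
|F(\zeta)-F(\zeta')|\;\leq\;Ce\ell^{-3/2+a}\sum_{|x|\leq3R}\big(1+|u(x)-u'(x)|\big)\,.
\end{equation}
The next lemma is the only place in the induction where the symmetry is used.

\begin{lemma}\label{response}
For $1\leq j\leq M^2$ there is a number $\lambda_j$, with $|\lambda_j|\leq e\ell^{-1/2}L^{O(b)}$, such that for every good $\zeta$
\[
\big|\bb E_\zeta F(\zeta_{j\tau})-\lambda_j\tau\,\Delta S_{j\tau}u(0)\big|\;\leq\;eL^{O(b)}j^{-1}.
\]
In particular, $|\bb E_\zeta F(\zeta_{j\tau})|\leq eL^{O(b)}j^{-3/4}$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{shift} with $t=j\tau$, $s=\ell$ and $w=6R$. Let $\chi$ be an even cutoff, smooth on scale $R$, equal to one on $[-3R,3R]$ and supported in $[-w,w]$. Put $\psi_0(x)=\chi(x)x^2/2$ and
\[
\lambda_j\;=\;\tau^{-1}\,\bb E\Big[F(\zeta^0_t)\sum_\beta c_\beta(\psi_0)X_\beta\Big]\,.
\]
The bound on $\lambda_j$ follows from $\|\psi_0\|\leq\ell^{3/2}L^{O(b)}$. Let $\phi$ and $\psi$ be the odd and the even part of $\chi\cdot(S_tu-S_tu(0))$. By \eqref{heat2} and Taylor's formula,
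\begin{equation}\label{norms}
\|\phi\|\leq L^{O(b)}j^{-1/4},\qquad\|\psi\|\leq L^{O(b)}j^{-3/4},\qquad\|\psi-\Delta S_tu(0)\,\psi_0\|\leq L^{O(b)}j^{-5/4}.
\end{equation}
We may assume that $\|\phi\|+\|\psi\|\leq1$, since otherwise $j\leq L^{O(b)}$ and the claim is trivial.

Run $\zeta$ with the original clocks and $\zeta^0$ with the clocks tilted by $\phi+\psi$. By \eqref{shifted}, after a constant shift, the expected distance between their heights at time $t$ is at most $2L^{1/2}M^{-200}$ on $[-3R,3R]$. Hence \eqref{lip} gives
\begin{equation}\label{rep1}
\bb E_\zeta F(\zeta_t)\;=\;\bb E\big[\Psi_{\phi+\psi}F(\zeta^0_t)\big]+O(eM^{-190})\,.
\end{equation}
Rounding the odd part of $h$, we obtain a good state which is invariant under the reflection and whose centered height is within one of the odd part of $u$. Started from that state, $F$ has mean zero at all times. The same argument therefore gives
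\begin{equation}\label{rep2}
0\;=\;\bb E\big[\Psi_\phi F(\zeta^0_t)\big]+O(eM^{-190})\,.
\end{equation}
Subtract \eqref{rep2} from \eqref{rep1}, and use \eqref{taylor} and \eqref{norms}. The last assertion follows from \eqref{heat2}.
\end{proof}

\begin{proof}[Proof of {\rm(H1)}]
By \eqref{profile} and \eqref{loccomp}, we may replace the $L$-regular initial state by a good state $[v]$. This changes $Z_t(0)$ by $O(L^b)$ in $L^p$. Let $N=\lfloor t/\tau\rfloor\leq M^2$. By \eqref{known},
\begin{equation}\label{duhamel}
\bb Eu_t\;=\;S_tu+\sum_{j=2}^{N-1}S_{t-(j+1)\tau}\,\bb Er_\tau(\zeta_{j\tau})+O(e)\,.
\end{equation}
In particular $\bb Eu_t=S_tu+O(M^2e)$. Note that $\bb Er_\tau(\zeta_{j\tau})(0)=\bb EF(\zeta_{(j-1)\tau})$, and similarly at other points by translation.

Let $j_0=\lceil M^{8/5}\rceil$ and $\lambda=\lambda_{j_0}$, so that $|\lambda|\leq L^{-\kappa/2}$. By Lemma~\ref{response}, the terms $j\leq j_0$ of \eqref{duhamel} add up to at most $eL^{O(b)}j_0^{1/4}$. For $j>j_0$ apply the lemma, with index $j_0$, to the state at time $(j-1-j_0)\tau$. Since $|\lambda|M^2\leq1$, the rough bound on $\bb Eu$ and \eqref{heat1} yield
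\[
\bb Er_\tau(\zeta_{j\tau})\;=\;\lambda\tau\,\Delta S_{(j-1)\tau}u+O(eL^{O(b)}/j_0)\,.
\]
Both $j_0^{1/4}$ and $M^2/j_0$ are $O(M^{2/5})$. Hence
\[
\bb Eu_t\;=\;S_tu+\lambda\tau(N-1-j_0)_+\,\Delta S_{t-2\tau}u+O(eM^{2/5}L^{O(b)})\,.
\]
By \eqref{heat2}, the middle term differs from $\lambda t\Delta S_tu$ by at most $C|\lambda|(j_0\tau)^{\alpha/2}\leq eM^{2/5}L^{O(b)}$. Also, $S_tu+\lambda t\Delta S_tu$ differs from $e^{t(D+\lambda)\Delta}u$ by at most $C\lambda^2L^\alpha\leq e$.

Put $D_{(L)}=D+\lambda$. By \eqref{cauchy}, it is within $CL_0^{-\kappa/2}$ of $D_0(\rho)$. The total error is at most
\[
eM^{2/5}L^{O(b)}\;=\;L^{1/2-\kappa}M^{-1/10+\kappa}L^{O(b)},
\]
which proves (H1), because $b$ is small compared with $a$.
\end{proof}

\subsection{The remaining estimates}\label{s55}

\begin{proof}[Proof of {\rm(H2)}]
As above we start from $[v]$. Since $|\lambda|L^\alpha\leq\sqrt L$, it suffices to show that $\|Z_t(0)\|_p=o(y)$, where $y=L^{1/2+b/2}$.

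Divide $[0,t]$ into intervals of length $\tau$, the first one possibly shorter. In each, replace the increment $Z$ by its local version \eqref{hat} for the current state. The conditional means add up to $O(M^2e)$. Splitting $\bb Z$ into residue classes modulo $3\lceil R\rceil$ and using Hoeffding's lemma, the centered contribution of the interval ending at $t-j\tau$, $j\geq1$, is conditionally subgaussian of order $CR\ell^{1+b+2\delta}\sum_xS_{j\tau}(0,x)^2$. These orders add up to at most $CL\ell^{b+5\delta}$, and the last interval is bounded by \eqref{hat}. Hence there is a likely event $\mc G$ on which
\[
|Z_t(0)|\;\leq\;L^{1/2+3\delta}\ell^{b/2}\;=\;o(y)\,.
\]

On the complement we need a bound which does not use the regularity of $\zeta_s$. Let $K=\lceil L^{\theta/4}\rceil$, divide $[0,t]$ into $K^2$ intervals of length $t'$, and put $v_j=S_{jt'}v$. Run $[v_j]$ with the clocks of the $j$-th interval, and let $Y_j$ be the maximal distance on $[-L^3,L^3]$ between the resulting centered height and $v_{j+1}$. The $Y_j$ are independent. By (H2) on scale $L/K$, we have $\|Y_j\|_p\leq CL^{3/p}K^{-1/2}y\leq K^{-1/3}y$. Apply \eqref{loccomp} in each time interval, on windows which shrink by $L^{5/2}$ at each step. Outside an event of superpolynomially small probability,
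\[
|Z_t(0)|\;\leq\;\sum_j(Y_j+2\log^2L)\;\leq\;2K^2y+\sum_jY_j\mathbf 1\{Y_j>y\}\,.
\]
By \eqref{rosenthal}, the last sum has $L^p$ norm at most $Cy(K^{2-p/3}+K^{2/p-1/3})=o(y)$. Finally, $K^2y\,\bb P[\mc G^c]^{1/p}\leq K^2L^{-\theta}y=o(y)$.
\end{proof}

\begin{lemma}\label{clt}
Let $L^{9/10}\leq\ell\leq L/2$, $\tau=\ell^2$ and $\tau'=\tau^{1-\kappa/3}$. Add a second class particle to box $0$ of a good state. If $X$ is an independent random walk with generator $D\Delta$ started at $0$, then
\[
\max_{|y|\leq R_\ell}\big|\bb P[Q_\tau<y]-\bb P[Q_{\tau'}+X_{\tau-\tau'}<y]\big|\;\leq\;\ell^{-\kappa/3}.
\]
Consequently, $|\bb EQ_\tau|\leq\ell^{1-\kappa/4}$ and $|\bb EQ_\tau^2-2D\tau|\leq\ell^{2-\kappa/4}$.
\end{lemma}
\begin{proof}
Let $\zeta^+$ be the state with the added particle, so that $h^+_t(y)-h_t(y)=\mathbf 1\{Q_t<y\}$. The difference to be estimated equals
\[
\bb E\,r_{\tau-\tau'}(\zeta^+_{\tau'})(y)-\bb E\,r_{\tau-\tau'}(\zeta_{\tau'})(y)\,.
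\]
By Lemma~\ref{local}, we may remove from $\zeta^+$ a particle located in $[4R_\ell,5R_\ell]$. The resulting state is joined to $\zeta$ by $CR_\ell$ elementary moves. By (H4) on scale $\sqrt{\tau'}$ and \eqref{known}, the difference is at most
\[
Ce_\ell R_\ell\,\ell^{(1-\kappa/3)(-3/2+a)}\;\leq\;\ell^{-\kappa/3}.
\]
For the moments, sum over $y$. By (H3), the tails beyond $R_\ell$ are negligible and $\|Q_{\tau'}\|_2\leq\ell^{1-\kappa/3+\delta}$.
\end{proof}

\begin{proof}[Proof of {\rm(H3)}]
By Lemma~\ref{persist}, an $L$-regular state is good at all times in $[t_0,L^2]$, where $t_0=2L^{6b}$, except with probability $L^{-4q}$. By finite speed and the Cauchy--Schwarz inequality, the exceptional event and the interval $[0,t_0]$ contribute $O(t_0)$ to the $L^q$ norm. Divide the remaining time into intervals of length $\tau$. Given a good state at its beginning, the maximal displacement in an interval has $L^q$ norm at most $\ell^{1+\delta}$, and the mean increment is bounded by Lemma~\ref{clt}. By Burkholder's inequality, the norm in (H3) is at most
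\[
Ct_0+CM\ell^{1+\delta}+M^2\ell^{1-\kappa/4}\;\leq\;CM^{-\delta}L^{1+\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of {\rm(H4)}]
We couple the two processes in three stages.

First use common clocks up to time $t_0=2L^{6b}$. It is likely that both states are then good, and are joined by $Ct_0$ elementary moves near the origin. After a further time $\tau$, their laws are within $L^{O(b)}\ell^{-3/2+a}$ in total variation, by (H4) on scale $\ell$. The laws of their restrictions to the complement of $[-R,R]$ are at negligible distance, by Lemma~\ref{local}. Couple the common part of the two laws identically, and couple the remainders so that these restrictions agree as often as possible. Up to a negligible probability, the states are now equal, or else they are good and coincide outside $[-R,R]$. The second case has probability at most $L^{O(b)}\ell^{-3/2+a}$.

Consider such a pair $\zeta,\zeta'$. By regularity, $\sum_x|u(x)-u'(x)|\leq\ell^{3/2}L^{O(b)}$. Use Lemma~\ref{shift} with $s=L/2$, $t=s^2$ and $w=L^{1+b}$, taking for $\phi$ the function $S_t(u-u')$ multiplied by a smooth cutoff equal to one on $[-w/2,w/2]$. By \eqref{heat1}, $\|\phi\|\leq M^{-3/2}L^{O(b)}$. By \eqref{taylor}, running $\zeta'$ with $\omega'$ changes its law by at most $C\|\phi\|$. By \eqref{shifted}, $\bb E|u_t(x)-u'_t(x)|\leq2L^{1/2}M^{-200}$.

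Moreover, it is likely that the two states at time $t$ are good and coincide outside $[-3w,3w]$. To see this, compare each of them, by Lemma~\ref{local}, with a third process whose clocks in $[-2w,2w]$ are resampled independently. For the tilted process use the Cauchy--Schwarz inequality and $\|\Psi_\phi\|_2\leq C$.

In the last stage, of length $\tau$, apply Lemma~\ref{path} and (H4) on scale $\ell$. The states fail to merge with probability at most $CwL^{1/2}M^{-200}\ell^{-3/2+a}\leq M^{-190}$.

The total time is less than $L^2$. The total variation distance is therefore at most
\[
L^{O(b)}\ell^{-3/2+a}\big(M^{-3/2}+M^{-190}\big)\;\leq\;L^{-3/2+a}L^{-a^2+O(b)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of {\rm(H5)}]
Center $J$ at the origin and use Lemma~\ref{shift} with $s=L$, $t=L^2$, $w=|J|$ and $\zeta=\zeta'$ flat. Let $\phi\geq0$ be a smooth bump on $J$ with $\|\phi\|=1$, so that $\sum_x\phi(x)\geq cL|J|^{1/2}\ell_1^{-b/2}$. The error in \eqref{shifted}, summed over $J$, is of smaller order. Thus, by \eqref{taylor},
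\[
cL|J|^{1/2}\ell_1^{-b/2}\;\leq\;\bb E\Big[(\Psi_\phi-1)\sum_{x\in J}u_t(x)\Big]\;\leq\;C\Big(\Var\sum_{x\in J}u_t(x)\Big)^{1/2}.
\]
Since $\ell_1^{-b}=M^{1000b}L^{-b}$, this gives (H5).
\end{proof}

This establishes $\mc H(L)$, and the proof of Theorem~\ref{main} is complete.

\section{Proof of Theorems~\ref{fixed}, \ref{second} and~\ref{joint}}\label{s6}

Apply Theorem~\ref{main} on a compact interval $I'\subset(0,n)$ which contains $I$ in its interior. The results of Section~\ref{s5} are now available for all large $L$.

\subsection{The diffusion coefficient}\label{s61}
By \eqref{cauchy}, the limit $D_\eps(\rho)=\lim_LD_{(L)}$ exists, is at least $D_0(\rho)/2$, and satisfies $|D_\eps(\rho)-D_{(L)}|\leq CL^{-\kappa}$. Let $\Phi_\eps$ be a primitive. If $|\rho-\rho'|\leq L^{-2}$, the test state used for \eqref{cauchy} is $L$-regular for both densities. Hence
\[
|D_\eps(\rho)-D_\eps(\rho')|\;\leq\;C|\rho-\rho'|^{\kappa/2}.
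\]
For any fixed large $L$ and all small $\eps$, Proposition~\ref{base} shows that (H1) also holds with the coefficient $D_0(\rho)$. Then $|D_\eps-D_0|\leq CL^{-\kappa}$ on $I'$. This proves the first assertion of Theorem~\ref{joint}.

\begin{proof}[Proof of Theorem~\ref{second}]
By Hoeffding's inequality and the Borel--Cantelli lemma, almost every initial state is good for all large integers $L$. Apply Lemma~\ref{clt} with $\tau=t$ and $L=\lceil2\sqrt t\rceil$. Since $Q_{\tau'}/\sqrt t\to0$ in probability and $D\to D_\eps(\rho)$, both claims follow.
\end{proof}

\subsection{One step on the ring}
On a ring with $N$ particles, heights satisfy $h(i+k)=h(i)+N$. We treat the two remaining statements together: either $\eps_k=\eps\leq\eps_0$ and $\Phi=\Phi_\eps$, or $\eps_k\to0$ and $\Phi=\Phi_0$. In both cases $D_{\eps_k}\to\Phi'$ uniformly on $I'$. Let $H=H^k$ solve
\begin{equation}\label{heq}
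\partial_tH=\Phi'(\partial_xH)\,\partial_x^2H\,,\qquad H(t,x+1)=H(t,x)+N/k\,,\qquad\partial_xH\in I'.
\end{equation}
Assume that $\partial_tH$ and $\partial_x^2H$ are bounded and H\"older continuous, uniformly in $k$. Define $L$ by $k=L^{3/2-3b/4}$.

\begin{lemma}\label{step}
Start the process on $\bb T_k$ from a state with heights $\lfloor kH(t,i/k)\rfloor$, and let $s\leq L^2$. With probability at least $1-k^{-10}$,
\[
\max_i\big|h_s(i)-kH(t+s/k^2,i/k)\big|\;=\;o(L^2/k)\,,
\]
uniformly in $t\leq T$ and $s$.
\end{lemma}
\begin{proof}
Let $w=\lfloor L^{1+b/10}\rfloor$ and $\rho_i=\partial_xH(t,i/k)$. Let $\zeta^i$ be a state on $\bb Z$ which coincides with the given one on $[i-w,i+w]$ and is continued with slope $\rho_i$, up to rounding. Run it with the clocks of the ring on that interval, and with independent clocks of its own elsewhere.

Both $w^{2-\alpha}/k$ and $L^{3(1-\alpha)}/k$ tend to zero. So, seen from $i$, the states $\zeta^i$ and $\zeta^{i+1}$ are $L$-regular for the density $\rho_i$, and good for the top scale $2L$. Since $R_L=o(w)$, Lemma~\ref{local} shows that, outside an event of probability $o(k^{-10})$, the processes $\zeta^i$ and $\zeta^{i+1}$ coincide on $[i-3,i+3]$ up to time $L^2$, for every $i$. Taking position $i$ from $\zeta^i$ then gives a solution of the graphical construction on the ring, which is therefore the process itself.

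By (H2), outside an event of probability $o(k^{-11})$, $h^i_s(i)$ is within $L^{1/2+2b/3}$ of $e^{sD_{(L)}\Delta}h^i(i)$. This error is $o(L^2/k)$, as $L^2/k=L^{1/2+3b/4}$. By Taylor's formula,
\[
e^{sD_{(L)}\Delta}h^i(i)\;=\;kH(t,i/k)+\frac sk\,\Phi'(\rho_i)\,\partial_x^2H(t,i/k)+o(L^2/k)\,.
\]
Equation \eqref{heq} finishes the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{fixed} and~\ref{joint}}
Apply Lemma~\ref{step} on consecutive time intervals of length $L^2$, restarting from the rounded solution at the beginning of each. By Lemma~\ref{comp}, the uniform distance between the actual heights and the restarted ones grows by at most $\log^2k$ in an interval. There are $O(k^2/L^2)$ intervals. A union bound over integer times and finite speed give, with probability tending to one,
\begin{equation}\label{track}
\sup_{t\leq T}\max_i\big|k^{-1}h_{tk^2}(i)-H(t,i/k)\big|\;\leq\;\max_i\big|k^{-1}h_0(i)-H(0,i/k)\big|+o(1)\,.
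\end{equation}

It suffices to consider deterministic initial states associated to $\gamma$, with $h_0(0)=0$. Then $k^{-1}h_0(\lfloor kx\rfloor)\to\int_0^x\gamma$ uniformly on $[0,1]$. If $\int_{\bb T}\gamma$ is $0$ or $n$, which can only happen in Theorem~\ref{joint}, the conclusion follows from conservation of mass.

Otherwise fix $\sigma>0$, and choose a smooth $\gamma^\sigma$ with the same mean as $\gamma$, with $\|\gamma^\sigma-\gamma\|_{L^1}\leq\sigma$, and with values in the interior of $I'$. In Theorem~\ref{joint} we may choose $I'$ after $\sigma$. Let $H^k$ solve \eqref{heq} with $H^k(0,0)=0$ and initial slope $\gamma^\sigma+N/k-\int_{\bb T}\gamma$. By Lemma~\ref{PDE} it has the required regularity, and $\partial_xH^k$ is within $\sigma+o(1)$ of $\rho$ in $L^1$, uniformly in time.

The function $H^k(t,\cdot)-H^k(0,\cdot)$ is periodic with mean zero. So is $\partial_x\int_0^t\Phi(\rho_s)ds$, whose derivative is $\rho_t-\gamma$. They therefore differ by at most $C\sigma+o(1)$ uniformly. Let $k\to\infty$ and then $\sigma\to0$ in \eqref{track}. We obtain
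\[
k^{-1}h_{tk^2}(\lfloor kx\rfloor)\;\longrightarrow\;\int_0^x\gamma+\partial_x\int_0^t\Phi(\rho_s(x))\,ds
\]
in probability, uniformly on $[0,T]\times[0,1]$. Since $J=h_0-h$, this gives \eqref{fick}. A summation by parts gives \eqref{hl} for smooth $G$, and hence for continuous $G$. \qed

\section{Appendix}

We list here, without proofs, the standard facts used above.

Let $S_t=e^{tD\Delta}$ on $\bb Z$, with $D$ in a compact subset of $(0,\infty)$. For $j\geq0$ and $1\leq r\leq\infty$,
\begin{equation}\label{heat1}
\|\nabla^jS_t(0,\cdot)\|_{\ell^r}\;\leq\;C_j(1+t)^{-(j+1-1/r)/2}.
\end{equation}
If $|f(x)-f(y)|\leq\Lambda|x-y|^\alpha+B$, then for $j\geq1$
\begin{equation}\label{heat2}
\|\nabla^jS_tf\|_\infty\;\leq\;C_j\big(\Lambda(1+t)^{\alpha/2}+B\big)(1+t)^{-j/2}.
\end{equation}
Rosenthal's inequality for independent nonnegative variables reads
\begin{equation}\label{rosenthal}
\Big\|\sum_jY_j\Big\|_p\;\leq\;C_p\Big(\sum_j\bb EY_j+\Big(\sum_j\bb EY_j^p\Big)^{1/p}\Big)\,.
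\end{equation}

\begin{lemma}[Appendices 1 and 2 of \cite{kl}]\label{KL}
For a process which is reversible for $\nu$, with Dirichlet form $\mf D$, and for bounded functions $U_s$,
\[
\log\bb E_\nu\exp\int_0^tU_s(\eta_s)\,ds\;\leq\;\int_0^t\sup_{\|F\|_{L^2(\nu)}=1}\Big\{\int U_sF^2d\nu-\mf D(F)\Big\}\,ds\,.
\]
If $m_1,\dots,m_d$ are independent with law $\nu_\rho$, then $|E[g(m_1)\mid\sum_im_i=N]-\Phi_0(N/d)|\leq C/d$, uniformly for $N/d$ in a compact subset of $(0,n)$.
\end{lemma}

The last lemma combines the $L^1$ theory of the filtration equation with the De Giorgi--Nash and Schauder estimates.

\begin{lemma}[See \cite{lsu,vaz}]\label{PDE}
Let $\Phi$ be continuous and increasing on a compact interval $I$. For every measurable $\gamma:\bb T\to I$, the equation $\partial_t\rho=\partial_x^2\Phi(\rho)$, $\rho_0=\gamma$, has a unique distributional solution with values in $I$, and the solution map is a contraction in $L^1$. Suppose that $\Phi'$ is positive and H\"older continuous and that $\gamma$ is smooth. Then $\rho=\partial_xH$, where $\partial_tH=\Phi'(\partial_xH)\partial_x^2H$. On $[0,T]\times\bb T$, the functions $\partial_tH$ and $\partial_x^2H$ have H\"older norms bounded in terms of $\Phi$, $T$ and $\|\gamma\|_{C^2}$.
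\end{lemma}

\end{document}
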